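\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\dv}{div}

\title{The number of unstable modes of smooth Euler implosions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the unstable modes of smooth self-similar implosions of the isentropic Euler
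equations in dimensions $d=2,3$, for blow-up speeds near the critical speed at which
the known families accumulate. Let $k$ be the regularity threshold at the sonic point.
With no symmetry imposed on the perturbations, the unstable space has dimension of
exact order $k^{(d+1)/2}$ if $\gamma\ge1+2/d$, and of exact order $k^d$ if
$\gamma<1+2/d$. Each spherical harmonic of low degree carries $(1+o(1))k$ unstable
eigenvalues, and these become equidistributed on an explicit interval. The proof uses
an Evans function for an eigenvalue equation that degenerates on the sonic sphere.
Smoothness of the profile makes this equation periodic in an imaginary direction, and
the eigenvalues are counted through a boundary value problem on one period.
\end{abstract}

\noindent{\bf Key words.} Compressible Euler equations, implosion, sonic point,
Evans function, eigenvalue counting.

\noindent{\bf AMS subject classifications.} 35Q31 (35B44, 35B35, 34L20, 76N10)

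\section{Introduction}

An isentropic polytropic gas in $\R^d$ obeys the Euler equations
\begin{equation}\label{euler}
 \rho_t+\dv(\rho\,\mathbf u)=0,\qquad
 \mathbf u_t+\mathbf u\cdot\nabla\mathbf u+\rho^{\gamma-2}\nabla\rho=0 .
\end{equation}
Put $\ell=2/(\gamma-1)$. To describe a collapse at the origin at time $0$, with
blow-up speed $r>1$, one sets
\[
 (\mathbf u,\rho^{1/\ell})(t,x)=\tfrac1r(-t)^{1/r-1}(U,S)(\tau,y),\qquad
 \tau=-\tfrac1r\log(-t),\quad y=(-t)^{-1/r}x .
\]
Then \eqref{euler} becomes
\begin{equation}\label{ss}
\begin{aligned}
 U_\tau+(r-1)U+(y+U)\cdot\nabla U+\ell S\nabla S&=0,\\
 S_\tau+(r-1)S+(y+U)\cdot\nabla S+\ell^{-1}S\dv U&=0 .
\end{aligned}
\end{equation}
We study radial stationary solutions $(U,S)$ of \eqref{ss}, and write $v=y+U$.
The known smooth families accumulate at the critical speed
\[
 r_c=\begin{cases} r^*:=\dfrac{d+\ell}{\ell+\sqrt d},&\ell\le d,\\[2mm]
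 r_+:=1+\dfrac{d-1}{(1+\sqrt\ell)^2},&\ell\ge d.\end{cases}
\]
Our assumptions are the following, where $\BB$ is a closed ball centered at the origin:
\begin{align}
 &d\in\{2,3\}\text{ and }\gamma>1\text{ are fixed},\tag{H0}\\
 &(U,S)\in C^\infty(\BB)\text{ and }S>0,\tag{H1}\\
 &|v|<S\text{ inside }\BB\text{ and }|v|=S\text{ on }\partial\BB,\tag{H2}\\
 &b:=r_c-r\text{ is positive and small}.\tag{H3}
\end{align}
We call such a solution a \emph{smooth profile}. The ball $\BB$ is the section of the
backward sonic cone of the singularity. Its boundary is a node of the profile ODE, and
the ratio $k>1$ of the two eigenvalues at the node is the \emph{regularity threshold}.
Writing $X\asymp Y$ if $X/Y$ lies between positive constants that depend only on
$d$ and $\gamma$, one has (see Section~\ref{sec:prel})
\begin{equation}\label{kb}
 k\asymp b^{-1}\quad\text{if }\gamma\ge1+2/d,\qquad
 k\asymp b^{-1/2}\quad\text{if }\gamma<1+2/d .
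\end{equation}

\begin{remark}
The profile ODE goes back to Guderley \cite{Gu}. Sequences of smooth profiles with
$b\to0$ were constructed by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS1} for
$\ell\ne d$, under a nondegeneracy condition $S_\infty(d,\ell)\neq0$. For $d=3$ they
were constructed unconditionally by Buckmaster, Cao-Labora and G\'omez-Serrano
\cite{BCG} when $\gamma=7/5$, and by Shao, Wei, Wang and Zhang \cite{SWWZ} when
$\gamma=5/3$. Our results apply to all but finitely many members of each sequence.
The proofs use only (H0)--(H3).
\end{remark}

Smooth profiles underlie the blow-up theorems for the compressible Euler and
Navier--Stokes equations in \cite{MRRS2,BCG,SWWZ,CGSS} and, in higher dimensions,
for the defocusing Schr\"odinger equation \cite{MRRS3}. In these works the
linearized flow is shown to decay modulo a finite-dimensional space of unstable modes,
and the data are selected in a set of finite codimension. The unstable space comes from
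a compactness argument, which leaves its dimension undetermined.

Biasi \cite{Bi} computed the radial spectrum numerically for $k<8$. He found at
least $n-1$ unstable smooth modes for the $n$-th profile, and predicted that their
number grows roughly like $n$. Cicortas, Rodnianski and Sandine \cite{CRS} recently
proved that the profiles are unstable to shock formation under radial perturbations
that are small in $C^{\lfloor k\rfloor}$. They also exhibited at least
$\lfloor k\rfloor-j$ unstable directions in the $C^{j,1}$ topology, for
$j<\lfloor k\rfloor$. Their mechanism acts below the regularity threshold, and it does
not determine the number of smooth unstable modes. Chen, Shkoller and Vicol \cite{CSV}
did obtain a count without symmetry, but for a different, non-isentropic implosion
whose sound speed vanishes at the origin.

In this paper we find the order of the number of smooth unstable modes of isentropic
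implosions, with no symmetry assumption on the modes.

\subsection{Main results}

Let $u$ be the perturbation of $U$, and $\eta$ that of $\ell\log S$. The linearization
of \eqref{ss} is $(u,\eta)_\tau=\cL(u,\eta)$, where
\[
 \cL(u,\eta)=-\Big((r-1)u+v\cdot\nabla u+u\cdot\nabla U+\nabla(S^2\eta),\
 v\cdot\nabla\eta+S^{-\ell}\dv(S^\ell u)\Big).
\]
No characteristic enters $\BB$, so no boundary condition is imposed. Let
$\cU\subset C^\infty(\BB;\C^{d+1})$ be the span of the generalized eigenfunctions of
$\cL$ with eigenvalue $\Omega$ in $\{\Real\Omega>0\}$, and let $\cN=\dim\cU$.
Translations in space and time account for $d+1$ of these modes.

\begin{theorem}\label{main}
For every smooth profile with $b$ sufficiently small,
\[
 \cN\asymp k^{(d+1)/2}\quad\text{if }\gamma\ge1+2/d,\qquad
 \cN\asymp k^{d}\quad\text{if }1<\gamma<1+2/d .
\]
In particular, in three dimensions $\cN\asymp k^2$ for a monatomic gas and
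$\cN\asymp k^3$ for a diatomic gas.
\end{theorem}

Our second result locates these modes. On irrotational perturbations $u=\nabla\psi$,
the operator $\cL$ is induced by
\[
 \cL_0(\psi,\eta)=-\Big((r-2)\psi+v\cdot\nabla\psi+S^2\eta,\
 v\cdot\nabla\eta+S^{-\ell}\dv(S^\ell\nabla\psi)\Big).
\]
Fix a spherical harmonic $Y$ of degree $m$, and restrict $\cL_0$ to functions in
$C^\infty(\BB;\C^2)$ with angular dependence $Y$. Let $\cN_m$ be the number of its
eigenvalues with $\Real\Omega>0$, counted with algebraic multiplicity. Put
$\Omega_c=\frac12\big(d+\ell+2-(\ell+1)r_c\big)$, which is positive.

\begin{theorem}\label{main2}
{\rm(i)} There is $C=C(d,\gamma)$ such that, for $b$ small, $\cN_m\le Ck$ for all $m$,
and $\cN_m=0$ for $m\ge Cb^{-1/2}$.

{\rm(ii)} Along any sequence of smooth profiles with $b\to0$, and of degrees
$m=o(b^{-1/2})$, we have $\cN_m/k\to1$. Moreover, $k^{-1}$ times the counting measure
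of these $\cN_m$ eigenvalues converges weakly to the uniform probability measure on
$[0,\Omega_c]$.
\end{theorem}

\subsection{Discussion}

The case $m=0$ of Theorem~\ref{main2}(ii) gives the growth law predicted in \cite{Bi}.
Theorem~\ref{main} shows that the radial modes are a vanishing fraction of the total.
For every $\gamma$, the unstable harmonics extend up to a degree of order $b^{-1/2}$,
and a fixed proportion of them carry about $k$ eigenvalues each. The change of
exponent at $\gamma=1+2/d$ then comes from \eqref{kb}.

The results are spectral, and they are asymptotic as $r\uparrow r_c$. They do not cover
profiles of low index, such as those with $3<k<4$ in \cite{BCG}. We do not determine
whether $\cN$, divided by the indicated power of $k$, has a limit.

Several ingredients are known in other settings. Evans functions for eigenvalue systems
that degenerate at a sonic point, with that point sent to infinity by a stretched
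variable, were constructed by Lattanzio, Mascia, Nguyen, Plaza and Zumbrun \cite{LMNPZ}.
Jost functions for exponentially decaying potentials are classical \cite{Ne}. The
analogy between the sonic cone and a black hole horizon appears in \cite{MRRS2,MRRS3}.
For black holes, monodromy around the horizon was used by Motl and Neitzke \cite{MN}
to compute quasinormal modes. Modes of near-extremal horizons at frequencies comparable
to the surface gravity were analyzed in \cite{Jo,Hi}; here we need a frequency range
$k$ times larger. Section~\ref{sec:high} uses complex scaling \cite{AC} and
progressive paths \cite{Ol}.

\subsection{Abstract framework}

Vorticity plays almost no role in the count. Let $h_m$ be the dimension of the space of
spherical harmonics of degree $m$, so that $h_m\asymp(1+m)^{d-2}$.

\begin{lemma}\label{lem:vort}
Suppose that $b$ is small and that $\sum_mh_m\cN_m$ is finite. Then
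\[
 0\le \cN-\Big(\sum_{m\ge0}h_m\cN_m-1\Big)\le \frac{d(d-1)}2 .
\]
\end{lemma}

The proof is in Appendix~\ref{app:vort}. In each harmonic, the eigenvalue problem for
$\cL_0$ will be reduced to an equation
\begin{equation}\label{schr}
 \varphi''=(\lambda^2+\mu W+q)\varphi,\qquad 0<z<\infty,\qquad \mu=m(m+d-2),
\end{equation}
where $\lambda=\Omega-\Omega_0$ and $\Omega_0\to\Omega_c$. The sonic sphere lies at
$z=\infty$. Most unstable eigenvalues have $\Real\lambda<0$, so they are resonances
of \eqref{schr}, and oscillation theory on the half-line does not detect them.

Smoothness of the profile implies that $W$ and $q$ have an imaginary period $iT$, with
$T\asymp k$. We show that the eigenvalues, together with their reflections
$\lambda\mapsto-\lambda$, are the values of $\lambda$ at which the solutions regular at
$z=0$ and at $z=iT$ are proportional. If $\mu b$ is small, the potential is small on
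most of a path joining these two points. The eigenvalues then have the same density as
for a free problem on an interval of length $T$.

\subsection*{Plan of the paper}

Section~\ref{sec:prel} treats the profile, and Section~\ref{sec:evans} constructs the
Evans functions. Section~\ref{sec:low} estimates them at bounded frequencies.
Section~\ref{sec:high} excludes eigenvalues of high frequency or high degree, and
Section~\ref{sec:count} proves the theorems. The two appendices contain the complex
estimates on the profile and the treatment of vorticity. Constants $c,C>0$ depend only
on $d$ and $\gamma$ unless otherwise indicated, and $b$ is always small. From now on
$t$ denotes a real value of $z$, not time.

\section{Preliminaries}\label{sec:prel}

\subsection{Structure of profiles}

Write $v=ay$, $S=\sigma|y|$, $W=\sigma^2-a^2$ and $\chi=\log|y|$. Set
\begin{gather*}
 \beta=d-\ell(r-1),\qquad \delta=\tfrac12(\beta+r-2),\qquad
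 \Omega_0=\tfrac12(\beta+2-r),\\
 A(a)=\beta-da,\qquad p(a)=(d-1)a^2-2\delta a+r-1=(1-a)(r-1+a)-aA(a).
\end{gather*}
The stationary equations \eqref{ss} are equivalent to
$Wa_\chi=AW-ap$ and $W\sigma_\chi=-\sigma(W-p/\ell)$. This is the system of
\cite{MRRS1}, with $w=1-a$. Define $z$ by $\chi_z=W/\sigma$, with $z=0$ at the origin.
By (H1) and (H2), $z$ runs over $[0,\infty)$ in the interior of $\BB$. We obtain
$\sigma_z=-(W-p/\ell)$ and
\begin{equation}\label{ode}
 \sigma a_z=P:=AW-ap,\qquad \sigma W_z=-2H,\qquad H:=\sigma^2(W-p/\ell)+aP .
\end{equation}
Let $a_3\le a_2$ be the roots of $p$, and put
\[
 a_0=\beta/d,\qquad a_5=\beta/(d+\ell),\qquad \ve_3=a_2-a_3,\qquad \ve_5=a_2-a_5 .
\]

\begin{lemma}\label{lem:par}
For small $b\ge0$ we have $1<r<2$, $1<\beta<d$ and $0<a_3\le a_2<a_0$. Moreover,
\[
 \ve_3\asymp1,\ \ve_5\asymp b\quad(\ell<d);\qquad
 \ve_3\asymp b^{1/2},\ \ve_5\asymp1\quad(\ell>d);
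\]
and if $\ell=d$, then $\ve_3\asymp b^{1/2}$ and $\ve_5=\frac12\ve_3+O(b)$.
\end{lemma}

\begin{proof}
The formulas for $r_c$ give $1<r_c<\sqrt d$ and $\ell(r_c-1)<d-1$. If $r-1=(d-1)X^2$
with $X>0$, then
\[
 2\delta-2\sqrt{(d-1)(r-1)}=(d-1)\big[(1-X)^2-\ell X^2\big].
\]
Hence the roots of $p$ are real and positive for $1<r\le r_+$. They merge at
$1/(1+\sqrt\ell)$ when $r=r_+$, and $\ve_3\asymp(r_+-r)^{1/2}$ nearby. At $r=r_+$,
\[
 \ve_5=\frac{\sqrt\ell\,(\ell-d)}{(d+\ell)(1+\sqrt\ell)^2}.
\]
This settles the case $\ell>d$. It also settles $\ell=d$, because
$a_5-\frac12(a_2+a_3)$ is affine in $r$.

Next, $p(a_5)=\ell(d+\ell)^{-2}\big[dr^2-(d+\ell-\ell r)^2\big]$ has a simple zero at
$r=r^*$ and is negative for $r<r^*$. At $r=r^*$ the roots of $p$ are
$a_5=\sqrt d/(\ell+\sqrt d)$ and $1/(1+\sqrt d)$. The first is the larger when
$\ell<d$, which settles that case.

Finally, $p(a_0)=(1-a_0)(r-1+a_0)>0$ and $a_0>\delta/(d-1)$. Therefore $a_0>a_2$.
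\end{proof}

The next lemma holds whether or not the solution is smooth at the sonic sphere. We may
therefore use compactness in $r$, up to and including $r_c$.

\begin{lemma}\label{lem:mono}
For each small $b\ge0$, system \eqref{ode} has exactly one solution with
$\sigma\to\infty$ and $a$ bounded as $z\to0$. The functions $a$ and $z\sigma$ are
holomorphic in $(z^2,r)$ near $z=0$, with values $a_0$ and $1$ at $z=0$. The solution
exists for all $z>0$, converges to $(a,W)=(a_2,0)$, and satisfies
\begin{equation}\label{mono}
 a>a_2,\qquad a_z<0,\qquad W_z<0,\qquad 0<p/\ell<W<ap/A .
\end{equation}
\end{lemma}

\begin{proof}
With $s=1/\sigma$, the system reads
\[
 s_z=1-s^2(a^2+p/\ell),\qquad s\,a_z=-d(a-a_0)-s^2a(aA+p).
\]
The equation for $a(s)$ is of Briot--Bouquet type \cite{Hil}, with negative exponent
$-d$. It has a unique bounded solution, which is holomorphic in $(s^2,r)$, and
\[
 a=a_0-\frac{a_0p(a_0)}{d+2}s^2+O(s^4).
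\]
Then $s$ is an odd function of $z$ with $s_z(0)=1$. This proves the assertions at $z=0$.

For small $z$ we have $a_2<a<a_0$ and $P<0<H$. As long as these inequalities hold, so
does \eqref{mono}. In particular $a$ cannot reach $a_2$ at finite $z$, since the orbit
would then reach the equilibrium $(a_2,0)$. The functions $P$ and $H$ cannot vanish
together, since that forces $p(a)(a-a_5)=0$. If $P$ vanishes first, then
$\sigma P_z=-2AH<0$ there, which is impossible. If $H$ vanishes first, then
$\sigma H_z=P\,\partial_aH$ there, where at fixed $W$
\[
 \partial_aH=P-(d-2)aW-(1+2/\ell)ap-(a^2+\sigma^2/\ell)p'<0 .
\]
So $H_z>0$, which is also impossible. Thus \eqref{mono} holds for all $z$. The
monotone orbit converges to an equilibrium, and $(a_2,0)$ is the only one with
$a\ge a_2$.
\end{proof}

\subsection{Regularity at the sonic point}

Let $b>0$ and $c_*=(d-1)(d+\ell)/\ell$. The linearization of \eqref{ode} at $(a_2,0)$ is
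\[
 \begin{pmatrix}-p'&A/a\\ 2(1+1/\ell)ap'&-2(a+A)\end{pmatrix}_{a=a_2}.
\]
Its trace is $-2\Omega_0$ and its determinant is $2c_*\ve_3\ve_5$. We write its
eigenvalues as $-2\kappa$ and $-2\kappa k$, with $k>1$. Then
\begin{equation}\label{kappa}
 \kappa(k+1)=\Omega_0,\qquad
 2\kappa=\frac{c_*}{\Omega_0}\,\ve_3\ve_5\Big(1+\frac1k\Big).
\end{equation}
Together with Lemma~\ref{lem:par}, this gives \eqref{kb}. We set
\[
 T=\pi/\kappa\asymp k,\qquad \zeta=e^{-2\kappa z}.
\]

\begin{lemma}\label{lem:per}
For a smooth profile, $a$, $W$ and $\chi$ are holomorphic functions of $\zeta$ near
$\zeta=0$, and $\zeta$ is a smooth radial coordinate up to $\partial\BB$.
\end{lemma}

\begin{proof}
By the Poincar\'e--Dulac theorem \cite{IY}, there are analytic coordinates near the node
in which every orbit has the form
\[
 X_1=c_1\zeta,\qquad X_2=(c_2+c_3z)\zeta^k .
\]
The off-diagonal entries of the linearization are positive. So the slow eigenvector has
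components of the same sign, and the fast one has components of opposite signs. Our
orbit lies in $\{a>a_2,\ W>0\}$. Hence $c_1\ne0$, and $W/\zeta$ has a positive limit.

Since $\chi_z=W/\sigma$, the distance to $\partial\BB$ is comparable to $\zeta$. By
(H1), $X_1$ and $X_2$ are smooth functions of $\chi$ up to $\partial\BB$. Thus $\zeta$ is
a smooth coordinate, and $X_2$ is a smooth function of $\zeta\ge0$. This forces $c_3=0$,
and also $c_2=0$ unless $k$ is an integer. So $a$ and $W$ are holomorphic in $\zeta$.
Integrating $\chi_z=W/\sigma$ gives the claim for $\chi$.
\end{proof}

\section{Construction of the Evans function}\label{sec:evans}

\subsection{The reduced equation}

In $\cL_0(\psi,\eta)=\Omega(\psi,\eta)$, the first component gives
$\eta=-S^{-2}(\Omega+r-2+v\cdot\nabla)\psi$. The second becomes
\begin{equation}\label{wave}
 (\Omega+v\cdot\nabla)\big[S^{-2}(\Omega+r-2+v\cdot\nabla)\psi\big]
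 =S^{-\ell}\dv(S^\ell\nabla\psi).
\end{equation}
Put $\Omega=\Omega_0+\lambda$ and $B=S^{\ell-2}|y|^d$. The profile satisfies
$\dv(S^\ell v)=\beta S^\ell$. Using this, \eqref{wave} in the harmonic $Y$ takes the form
\[
 (BW\psi_\chi)_\chi-2\lambda aB\psi_\chi
 =\big[(\lambda+\delta)(aB)_\chi+(\lambda^2-\delta^2)B+\mu\sigma^2B\big]\psi,
\]
with $(aB)_\chi=\big(\beta-2a-2a\sigma_\chi/\sigma\big)B$. Define $\Theta$ by
$\Theta_z=a/\sigma$ and $\Theta(0)=0$. The substitution
\begin{equation}\label{subst}
 \psi=e^{\lambda\Theta}(B\sigma)^{-1/2}\varphi(z)\,Y
\end{equation}
yields \eqref{schr}, with
\begin{equation}\label{defq}
 q=h_z+h^2+\frac{\delta}{\sigma^2}\Big(\Omega_0W-\frac{2ap}{\ell}\Big),\qquad
 h=\frac{(B\sigma)_z}{2B\sigma}=\frac{(d-1)W+(1-1/\ell)p}{2\sigma}.
\end{equation}
By \eqref{ode}, $q$ is a linear combination of $W$ and $p(a)$, with coefficients that
are holomorphic in $(a,W)$ near $(a_2,0)$.

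Near $z=0$, Lemma~\ref{lem:mono} shows that $W-z^{-2}$ and $q-\frac14(d-1)(d-3)z^{-2}$
are even and holomorphic. Let
\[
 \varphi(z,\lambda)=z^{m+(d-1)/2}\big(1+O(z^2)\big)
\]
be the corresponding Frobenius solution of \eqref{schr}. It is entire in $\lambda^2$.
Both $|y|/z$ and $\Theta$ are even and holomorphic, so \eqref{subst} turns $\varphi$
into a function that is smooth at $y=0$. Every solution of \eqref{wave} in the
harmonic $Y$ that is smooth at the origin is a multiple of this one.

\subsection{Asymptotic behavior of the coefficients}

We need estimates in the complex plane that are uniform as $b\to0$. Put
\[
 L(t)=\min\{t,T\},\qquad
 \cW(\zeta)=\begin{cases}\zeta/(1-\zeta),&\ell\le d,\\ \zeta/(1-\zeta)^2,&\ell>d.\end{cases}
\]

\begin{proposition}\label{prop:coef}
{\rm(i)} There is $c_0>0$ such that $W$ and $q$ are holomorphic, and $W\ne0$, on
\[
 D=\{z:\ \Real z>0,\ |\Imag z|\le c_0L(\Real z)\}.
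\]
On $D$ the function $q-\frac14(d-1)(d-3)z^{-2}$ is uniformly bounded, $|q|\le C|W|$, and
\begin{equation}\label{logder}
 \frac{c}{L(\Real z)}\le\Real\Big(-\frac{W'}{W}\Big)\le\Big|\frac{W'}W\Big|
 \le\frac{C}{L(\Real z)} .
\end{equation}

{\rm(ii)} There is a number $w\asymp b$ with the following property. Given $\epsilon>0$,
for $b$ small enough, $W$ and $q$ extend to $\{\Real z\ge\epsilon T\}$ as holomorphic
functions of $\zeta$ that vanish at $\zeta=0$. On this half-plane $|q|\le C|W|$, and
$W/(w\cW(\zeta))\to1$ uniformly as $b\to0$.
\end{proposition}

The proof is given in Appendix~\ref{app:coef}.

\subsection{Solutions near the sonic point}

Write $\mu W+q=\sum_{j\ge1}Q_j\zeta^j$. Equation \eqref{schr} has the Frobenius solution
\[
 f(z,\lambda)=e^{-\lambda z}F(\zeta,\lambda),\qquad F=\sum_{j\ge0}F_j\zeta^j,\qquad
 F_0=1,\qquad 4j\kappa(\lambda+j\kappa)F_j=\sum_{n=1}^jQ_nF_{j-n}.
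\]
It is meromorphic in $\lambda$, with at most simple poles at $-\kappa,-2\kappa,\dots$.
Denote the Wronskian by $[f_1,f_2]=f_1f_2'-f_1'f_2$. Put
\[
 J(\lambda)=[f(\cdot,\lambda),\varphi(\cdot,\lambda)],\qquad
 E(\lambda)=\frac{J(\lambda)}{\Gamma(1+\lambda/\kappa)} .
\]
The Evans function $E$ is entire. Since $[f(\cdot,\lambda),f(\cdot,-\lambda)]=2\lambda$,
\begin{equation}\label{decomp}
 2\lambda\,\varphi(z,\lambda)=J(\lambda)f(z,-\lambda)-J(-\lambda)f(z,\lambda)
 \qquad(\lambda\notin\kappa\mathbb Z).
\end{equation}
In particular $J(-i)=\overline{J(i)}\ne0$, so $E\not\equiv0$.

\begin{lemma}\label{lem:mult}
The algebraic multiplicity of $\Omega_0+\lambda_0$ as an eigenvalue of $\cL_0$ in the
harmonic $Y$ equals the order of vanishing of $E$ at $\lambda_0$. If
$E(\lambda_0)=0$, then $e^{\lambda_0z}\varphi(z,\lambda_0)$ is holomorphic in $\zeta$
at $\zeta=0$.
\end{lemma}

\begin{proof}
The geometric multiplicity is at most one. So the algebraic multiplicity is the largest
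$n$ for which some polynomial family $\psi(\lambda)\in C^\infty(\BB)$, with
$\psi(\lambda_0)\ne0$, solves \eqref{wave} modulo $(\lambda-\lambda_0)^n$. Apply
uniqueness at the origin one order at a time. Modulo $(\lambda-\lambda_0)^n$, such a
family equals \eqref{subst} times a scalar polynomial that does not vanish at $\lambda_0$.

By Lemma~\ref{lem:per}, the factor $e^{\lambda(\Theta-z)}(B\sigma)^{-1/2}$ is
holomorphic and nonzero near $\zeta=0$. Hence the multiplicity is the order of the first
Taylor coefficient at $\lambda_0$ of
$\Phi(\zeta,\lambda):=e^{\lambda z}\varphi(z,\lambda)$ that is not smooth at $\zeta=0$.

Suppose first that $-\lambda_0/\kappa$ is not a positive integer. Choose a holomorphic
family of solutions $\hat f$ with $[f,\hat f]=1$. Then $\varphi-J\hat f$ is a
holomorphic multiple of $f$. The function $e^{\lambda_0z}\hat f(z,\lambda_0)$ is not
smooth in $\zeta$. Indeed, its Wronskian with $F(\zeta,\lambda_0)$ is
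$\pm\zeta^{-\lambda_0/\kappa}$, whereas the Wronskian in $z$ of two smooth functions of
$\zeta$ is $\zeta$ times a smooth function. So the first non-smooth coefficient occurs at
the order of $J$, which is the order of $E$.

Now let $\lambda_0=-j\kappa$ with $j\ge1$, and put $N=-\lambda/\kappa$. By \eqref{decomp},
\[
 \Phi=\frac{(N-j)J(\lambda)}{2\lambda}\cdot\frac{\zeta^N-\zeta^j}{N-j}\,F(\zeta,-\lambda)
 +\Phi_1(\zeta,\lambda),
\]
where $\Phi_1$ is holomorphic in $\zeta$ at $0$ and meromorphic in $\lambda$. The other
terms are regular at $\lambda_0$ for $\zeta>0$, so $\Phi_1$ has no pole there. The factor
$(N-j)J$ vanishes to the same order as $E$. At that order, and not before, a term
$\zeta^j\log\zeta$ appears.

In both cases the last assertion follows by setting $\lambda=\lambda_0$.
\end{proof}

\begin{lemma}\label{lem:right}
The zeros of $E$ in $\{\Real\lambda>0\}$ are real and simple, and satisfy
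$\lambda\le|\delta|<\Omega_0$. For each $\epsilon>0$, the number of them that exceed
$\epsilon$ is bounded uniformly in $b$ and $m$.
\end{lemma}

\begin{proof}
At such a zero, $\varphi$ and $\varphi'$ decay exponentially. The constant $\psi=1$ solves
\eqref{wave} with $\lambda=-\delta$. So $\varphi_*=e^{\delta\Theta}(B\sigma)^{1/2}$ is a
positive solution of $\varphi_*''=(\delta^2+q)\varphi_*$. With
$\Psi=\varphi/\varphi_*$, integration by parts gives
\[
 \int_0^\infty\varphi_*^2\big(|\Psi'|^2+(\lambda^2-\delta^2+\mu W)|\Psi|^2\big)\,dz=0 .
\]
Thus $\lambda$ is real and $\lambda\le|\delta|$. Also $|\delta|<\Omega_0$, because
$\beta>0$ and $r<2$. The zero is simple since
$|J'(\lambda)|=2\lambda\big|\int_0^\infty f\varphi\,dz\big|\neq0$.

By Sturm's oscillation and comparison theorems, the number of zeros exceeding $\epsilon$
is at most the number of zeros of $\varphi(\cdot,\epsilon)$ for $m=0$.
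Proposition~\ref{prop:coef}(i) gives $|q|\le CW\le Cz^{-c}$ for $z\ge1$. So
$\epsilon^2+q>0$ beyond some $Z(\epsilon)$, and at most one zero lies there. The number
of zeros in $(0,Z(\epsilon)]$ is bounded by compactness in $r$.
\end{proof}

\subsection{A second Evans function}

On the half-plane of Proposition~\ref{prop:coef}(ii), the coefficients of \eqref{schr}
have period $iT$. Continue $\varphi$ to this half-plane. The functions
$\varphi(\cdot\pm iT/2,\lambda)$ solve the same equation, so
\[
 G(\lambda):=\big[\varphi(\cdot+iT/2,\lambda),\ \varphi(\cdot-iT/2,\lambda)\big]
\]
is independent of $z$. It is an even entire function of $\lambda$.

\begin{lemma}\label{lem:G}
We have $G(\lambda)=iT\,E(\lambda)E(-\lambda)$, and
\begin{equation}\label{Gi}
 |G(i)|=\sinh T\,\lim_{z\to+\infty}\big(\varphi(z,i)^2+\varphi'(z,i)^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $f(z\pm iT/2,\lambda)=e^{\mp i\lambda T/2}e^{-\lambda z}F(-\zeta,\lambda)$.
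Inserting this in \eqref{decomp} gives
\[
 G(\lambda)=i\,J(\lambda)J(-\lambda)\,\frac{\sin\lambda T}{\lambda}.
\]
The first claim follows from
$\Gamma(1+\lambda/\kappa)\Gamma(1-\lambda/\kappa)=\lambda T/\sin\lambda T$. For the
second, \eqref{decomp} shows that $\varphi(z,i)=\Imag\big(J(i)f(z,-i)\big)$. Hence the
limit in \eqref{Gi} is $|J(i)|^2$.
\end{proof}

\section{Evans function bounds at bounded frequencies}\label{sec:low}

\begin{proposition}\label{prop:low}
For each smooth profile and each $m$ there is a number $\cA>0$ such that
$\mathfrak u(\lambda):=T^{-1}\log|G(\lambda)/\cA|$ has the following properties.

{\rm(i)} If $\mu b\le M$, then $\mathfrak u\le C(M,R)$ on $\{|\lambda|\le R\}$, and
$\mathfrak u(i)\ge-C(M)$.

{\rm(ii)} Along any sequence with $b\to0$ and $\mu b\to0$, we have
$\mathfrak u(\lambda)\le|\Imag\lambda|+o(1)$ uniformly on compact sets, and
$\mathfrak u(i)\ge1-o(1)$.
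\end{proposition}

\begin{proof}
Let $|\lambda|\le R$. In the upper bounds, constants may depend on $R$. Fix $m_0\ge1$ so
that $|q|\le\mu W/2$ on $(0,\infty)$ whenever $m\ge m_0$. Put $z_0=1$ if $m<m_0$.
Otherwise define $z_0$ by $\mu W(z_0)=2$. In both cases $|\mu W+q|\le C$ on
$[z_0,\infty)$. By Proposition~\ref{prop:coef}(ii), $z_0\le C(M)T$ in case (i), and
$z_0=o(T)$ in case (ii). We take
\[
 \cA=\varphi(z_0,i)^2+\varphi'(z_0,i)^2 .
\]

We claim that
\begin{equation}\label{z0}
 |\varphi(z_0,\lambda)|+|\varphi'(z_0,\lambda)|\le C\cA^{1/2}e^{Cz_0}.
\end{equation}
For $m<m_0$ this follows from compactness in $(r,\lambda)$. For $m\ge m_0$ we have
$\mu W+q-1\ge0$ on $(0,z_0]$. So $\varphi_1:=\varphi(\cdot,i)$ is positive and
increasing there. The ratio $\Psi=\varphi(\cdot,\lambda)/\varphi_1$ satisfies
$\Psi(0)=1$ and
\[
 \Psi'(z)=(\lambda^2+1)\int_0^z\frac{\varphi_1(t)^2}{\varphi_1(z)^2}\,\Psi(t)\,dt .
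\]
Thus $|\Psi'|\le(R^2+1)\int_0^z|\Psi|$, and \eqref{z0} follows.

Fix $\epsilon\in(0,1]$ and put $z_1=\max\{z_0,\epsilon T\}$. By Gronwall's inequality,
\eqref{z0} also holds with $z_1$ in place of $z_0$, with $C$ independent of $\epsilon$.
Next we integrate \eqref{schr} along the vertical segments from $z_1$ to $z_1\pm iT/2$.
On them $|\mu W+q|\le C_\epsilon(\mu+1)b$. The propagator of
$\varphi''=\lambda^2\varphi$ over a vertical distance $s$ has norm at most
\[
 C(1+s)e^{|\Imag\lambda|s}\le C_\epsilon e^{(|\Imag\lambda|+\epsilon)s}.
\]
Treating $\mu W+q$ as a perturbation, and using Gronwall's inequality again, we obtain
\begin{equation}\label{upper}
 |G(\lambda)|\le C_\epsilon\,\cA\,
 \exp\Big(Cz_1+\big(|\Imag\lambda|+\epsilon+C_\epsilon(\mu+1)b\big)T\Big).
\end{equation}

For the lower bound, $\varphi_1=\varphi(\cdot,i)$ satisfies
\[
 \big|\big(\log(\varphi_1^2+\varphi_1'^2)\big)'\big|\le|\mu W+q| .
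\]
By Proposition~\ref{prop:coef}(ii),
$\int_{z_0}^\infty|\mu W+q|\,dz\le C\epsilon T+C_\epsilon(\mu+1)bT$. So \eqref{Gi} gives
\begin{equation}\label{lower}
 |G(i)|\ge\cA\,\sinh T\,\exp\big(-C\epsilon T-C_\epsilon(\mu+1)bT\big).
\end{equation}
Part (i) is \eqref{upper} and \eqref{lower} with $\epsilon=1$. For part (ii), pass to
the limit along the sequence and then let $\epsilon\to0$.
\end{proof}

\section{High-frequency estimates}\label{sec:high}

\subsection{Large temporal frequencies}

\begin{proposition}\label{prop:highfreq}
There is $R_0$, independent of $b$ and $m$, such that $E$ has no zero with
$-\Omega_0\le\Real\lambda\le0$ and $|\Imag\lambda|\ge R_0$.
\end{proposition}

\begin{proof}
Let $\lambda$ be such a zero. By conjugation we may assume $\Imag\lambda=-\omega$ with
$\omega\ge R_0$. Then $\lambda^2=-\omega^2+O(\omega)$.

Shrink $c_0$ so that $Cc_0\le\pi/4$ in \eqref{logder}. For $z\in D$ with $t=\Real z$ and
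$\Imag z\ge0$, integration of \eqref{logder} in the vertical direction gives
\begin{equation}\label{argW}
 -\frac\pi4\le\arg W(z)\le-c\,\frac{\Imag z}{L(t)},\qquad |W(z)|\ge\tfrac13W(t).
\end{equation}
Put $c'=\min\{c,\frac12\}$. Let $\theta\le\min\{c_0,1\}$ be a small constant and
$\vartheta=\arctan\theta$. Let $t_1$ be the least $t\ge T$ with
$\mu W(t)\le9\omega^2$. We use the path
\[
 z(t)=t+i\theta\big(L(t)+(t-t_1)_+\big),\qquad t>0 .
\]
It is horizontal for $T<t<t_1$, has slope $\theta$ elsewhere, and lies in
$D\cup\{\Real z\ge T\}$. For $R_0$ large we have $\Real\big(\lambda(1+i\theta)\big)>0$.
So, by Lemma~\ref{lem:mult}, $\varphi$ and $\varphi'$ decay exponentially along the path.

Multiply \eqref{schr} by $\bar\varphi\,dz$ and integrate over $t>\epsilon$. This gives
\begin{equation}\label{energy}
 \frac{\varphi_t\bar\varphi}{z_t}\Big|_{t=\epsilon}
 +\int_\epsilon^\infty\Big(\frac{|\varphi_t|^2}{z_t}
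 +z_t(\lambda^2+\mu W+q)|\varphi|^2\Big)dt=0 .
\end{equation}
For $d=3$, the boundary term tends to $0$ with $\epsilon$, and $q$ is bounded. For $d=2$,
write $\varphi=t^{1/2}\Psi$. The boundary term, together with the contributions on
$(\epsilon,1)$ of $|\varphi_t|^2/z_t$ and of the part $-1/(4z^2)$ of $q$, tends to
\[
 \frac1{1+i\theta}\Big(\int_0^1t|\Psi_t|^2dt+\tfrac12|\Psi(1)|^2\Big).
\]
The rest of $q$ is bounded on the path.

Now multiply \eqref{energy} by $e^{-i(1-c')\vartheta}$. All the terms that carry a factor
$1/z_t$ acquire a nonpositive imaginary part. We reach a contradiction if we show that
\begin{equation}\label{sign}
 \Imag\Big(e^{-i(1-c')\vartheta}z_t\big(-\omega^2+O(\omega)+\mu W\big)\Big)<0
\end{equation}
on the whole path.

On the slanted pieces, the prefactor has argument $c'\vartheta$. For $R_0$ large,
depending on $\theta$,
\[
 \Imag\big(e^{ic'\vartheta}(-\omega^2+O(\omega))\big)\le-\tfrac12\omega^2\sin c'\vartheta .
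\]
If $z(t)\in D$, then $\Imag(e^{ic'\vartheta}W)\le0$ by \eqref{argW}, since
$\Imag z\ge\theta L(t)$. If $z(t)\notin D$, then $t-t_1\ge(c_0/\theta-1)T$.
Proposition~\ref{prop:coef}(ii) then gives
\[
 \mu|W(z(t))|\le C\mu W(t_1)e^{-2\pi(t-t_1)/T}\le C\omega^2e^{-2\pi c_0/\theta}
 \le\tfrac14\omega^2\sin c'\vartheta,
\]
provided $\theta$ was chosen small enough. So \eqref{sign} holds on these pieces.

On the horizontal piece, $z_t=1$ and $\mu|W|\ge3\omega^2$. The argument of
$e^{-i(1-c')\vartheta}W$ lies in $[-\pi/2,-\vartheta/2]$. Hence the left side of
\eqref{sign} is at most
\[
 -3\omega^2\sin(\vartheta/2)+\omega^2\sin\vartheta+O(\omega),
\]
which is negative for $R_0$ large.
\end{proof}

\subsection{Large angular frequencies}

\begin{proposition}\label{prop:highang}
For each $R$ there is $M$ such that $G(\lambda)\ne0$ whenever $|\lambda|\le R$ and
$\mu b\ge M$.
\end{proposition}

\begin{proof}
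Let $z_1=\kappa^{-1}\log10$. Let $z(t)$ be the path on which $\varrho=e^{-\kappa z}$
follows the polygon from $\frac1{10}$ through $-\frac i{10}$ to $-\frac1{10}$. It joins
$z_1$ to $z_1+iT$. On this path and on $(0,z_1]$ we have $|W|\ge cb$ and $|q|\le C|W|$.
Hence, on both,
\[
 \lambda^2+\mu W+q=\mu W(1+\mathfrak e),\qquad |\mathfrak e|\le C(1+R^2)/M .
\]
For $M$ large, integration over $(0,z_1)$ gives $\Real(\varphi'\bar\varphi)(z_1)>0$.
There is no boundary term at $0$, because $m\ge1$.

Let $K=(\mu W)^{1/2}$, continued along the path from its positive value at $z_1$. By
Proposition~\ref{prop:coef}(ii),
\[
 K=(\mu w)^{1/2}\varrho\,(1-\varrho^2)^{-\iota}(1+o(1)),
\]
with $\iota=\frac12$ or $\iota=1$. In particular $K(z_1+iT)=-K(z_1)$. We have
$dz=-d\varrho/(\kappa\varrho)$, and $-d\varrho$ has argument $\pm\pi/4$. Therefore
$|\arg(Kz_t)|\le\pi/3$. Cauchy's estimate gives $|K'/K^2|\le C\kappa M^{-1/2}$.

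The quantity $I=\Real(\varphi'\bar\varphi/K)$ satisfies
\[
 I_t=\Real\big(Kz_t(1+\mathfrak e)\big)|\varphi|^2
 +\Real(Kz_t)\Big|\frac{\varphi'}K\Big|^2
 -\Real\Big(Kz_t\,\frac{K'}{K^2}\,\frac{\varphi'}{K}\,\bar\varphi\Big).
\]
For $M$ large the right side is nonnegative. Thus $I(z_1+iT)\ge I(z_1)>0$.

If $G(\lambda)=0$, then $\varphi(z+iT)=c_1\varphi(z)$ for some constant $c_1$. This
gives $I(z_1+iT)=-|c_1|^2I(z_1)\le0$, a contradiction.
\end{proof}

\section{Counting the unstable modes}\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Lemma~\ref{lem:mult}, $\cN_m$ is the number of zeros of $E$ with
$\Real\lambda>-\Omega_0$. By Lemma~\ref{lem:right} and Proposition~\ref{prop:highfreq},
they all lie in the rectangle
\[
 \mathcal R=\{|\Real\lambda|<\Omega_0,\ |\Imag\lambda|<R_0\}.
\]
This rectangle is invariant under $\lambda\mapsto-\lambda$. So, by Lemma~\ref{lem:G},
$G$ has exactly $2\cN_m$ zeros in $\mathcal R$.

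(i) Proposition~\ref{prop:highang} provides $M$ such that $\cN_m=0$ if $\mu b\ge M$. If
$\mu b\le M$, apply Jensen's formula on a fixed large disc centered at $i$.
Proposition~\ref{prop:low}(i) then gives $\cN_m\le CT\le Ck$.

(ii) We use the compactness theorem for subharmonic functions
\cite[Theorem 4.1.9]{Ho}, in the following form. Let $\mathfrak u_n$ be subharmonic on
$\C$, locally uniformly bounded above, and bounded below at some point. Then a
subsequence converges in $L^1_{\rm loc}$ to a subharmonic function
$\mathfrak u_\infty$, and along it
$\limsup\mathfrak u_n\le\mathfrak u_\infty$ at every point.

Apply this to the functions of Proposition~\ref{prop:low}(ii). Any limit satisfies
$\mathfrak u_\infty\le|\Imag\lambda|$ and $\mathfrak u_\infty(i)\ge1$. By the maximum
principle, $\mathfrak u_\infty=\Imag\lambda$ in the upper half-plane. Since $G$ is even,
$\mathfrak u_\infty=|\Imag\lambda|$ almost everywhere. So the whole sequence converges to
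$|\Imag\lambda|$. Taking Laplacians and using $T=\pi/\kappa$, we find
\begin{equation}\label{density}
 \kappa\sum_{G(\lambda)=0}\delta_\lambda\ \longrightarrow\
 \text{Lebesgue measure on }\R
\end{equation}
in the vague topology on $\C$, where $\delta_\lambda$ is the unit mass at $\lambda$.

Since $\Omega_0\to\Omega_c$, it follows that $\kappa\cN_m\to\Omega_c$. By \eqref{kappa},
this says that $\cN_m/k\to1$.

Finally, fix $\epsilon>0$. By Lemma~\ref{lem:right}, $E$ has only a bounded number of
zeros with $\Real\lambda>\epsilon$. So, with a bounded number of exceptions, the zeros of
$E$ and of $G$ in $\{\Real\lambda<-\epsilon\}$ coincide. By \eqref{density}, at most
$C\epsilon k+o(k)$ zeros lie in $\mathcal R\cap\{|\Real\lambda|\le\epsilon\}$. Hence the
zeros of $E$ in $\mathcal R$ become equidistributed on $[-\Omega_c,0]$. As
$\Omega=\Omega_0+\lambda$, this is the last claim.
\end{proof}

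\begin{proof}[Proof of Theorem~\ref{main}]
There is $c>0$ such that $\cN_m\ge k/2$ whenever $b\le c$ and $m\le cb^{-1/2}$.
Otherwise we could select a sequence contradicting Theorem~\ref{main2}(ii). Together
with Theorem~\ref{main2}(i) and $h_m\asymp(1+m)^{d-2}$, this gives
\[
 \sum_{m\ge0}h_m\cN_m\asymp k\,b^{-(d-1)/2}.
\]
By Lemma~\ref{lem:vort}, $\cN$ has the same order. The theorem now follows from
\eqref{kb}.
\end{proof}

\appendix

\section{The profile in the complex plane}\label{app:coef}

\begin{proof}[Proof of Proposition~\ref{prop:coef}]
\emph{Step 1: slow and fast variables.} Put
\[
 \alpha=a-a_2,\qquad \Pi=(\alpha+\ve_3)(\alpha+\ve_5),\qquad g(\alpha)=\alpha\Pi,
 \qquad \xi=-P/g .
\]
Then $p=(d-1)\alpha(\alpha+\ve_3)$ and $A(W-p/\ell)=P+c_*g$. By \eqref{mono},
$0<\xi<c_*$ on the real orbit. From \eqref{ode} we compute
\[
 \sigma P_z=-\Lambda P-2c_*\sigma^2g,\qquad
 \Lambda:=2\sigma^2+2aA+dW+p+ap' .
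\]
Consequently,
\begin{equation}\label{sf}
 \sigma\alpha_z=-\xi g(\alpha),\qquad
 \sigma\xi_z=2c_*\sigma^2-\Lambda\xi+g'(\alpha)\xi^2,
\end{equation}
and
\[
 W=\varpi\,p,\qquad \varpi:=\frac1A\Big(a-\frac{\xi(\alpha+\ve_5)}{d-1}\Big).
\]
The coefficients of \eqref{sf} are holomorphic in $(\alpha,\xi)$ for $|\alpha|$ small and
$|\xi|\le2c_*$, uniformly in $b$. At $\alpha=0$ we have $\sigma=a_2$,
$\Lambda=2a_2\Omega_0$ and $g'=\ve_3\ve_5=O(\kappa)$. Put $\xi_0=c_*a_2/\Omega_0<c_*$.
Then
\begin{equation}\label{fast}
 \xi_z=-2\Omega_0(\xi-\xi_0)+O(|\alpha|+\kappa).
\end{equation}

Let $\nu>0$ be small. Apply Lemma~\ref{lem:mono} at $r=r_c$, continuous dependence on
$r$, and the monotonicity of $\alpha$. Together with \eqref{fast}, they give $Z=Z(\nu)$
such that, for $b$ small depending on $\nu$,
\[
 0<\alpha\le\nu,\qquad |\xi-\xi_0|\le C\nu\qquad\text{for real }z\ge Z,
\]
and $\alpha(Z)\ge c(\nu)>0$.

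Start from a real point $z\ge Z$, and continue the solution along a segment whose
direction has argument at most $\vartheta_0<\pi/2$ in absolute value. The linear term in
\eqref{fast} is damping in such a direction. So, as long as $|\alpha|\le2\nu$, the
solution continues and $\xi-\xi_0=O(\nu)$, with a constant depending on $\vartheta_0$.
There
\begin{equation}\label{slow}
 \alpha_z=-\frac{c_*}{\Omega_0}\,g(\alpha)(1+O(\nu)),\qquad
 \varpi=\varpi_0(1+O(\nu)),\qquad |q|\le C|W| .
\end{equation}
Here $\varpi_0$ is the value of $\varpi$ at $(0,\xi_0)$. It satisfies $\varpi_0\asymp1$,
because $\varpi>1/\ell$ on the real orbit. The bound on $q$ follows from \eqref{defq},
since $|p|\le C|W|$.

\emph{Step 2: proof of {\rm(i)}.} We have
$\Pi-\ve_3\ve_5=\alpha(\alpha+\ve_3+\ve_5)$. So, for real $z\ge Z$, \eqref{slow} gives
\begin{equation}\label{Pi}
 (1/\Pi)_z\asymp1-\ve_3\ve_5/\Pi .
\end{equation}
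Since $\ve_3\ve_5\asymp1/T$, it follows that $1/\Pi(z)\asymp L(z)$ for $z\ge Z$, with
constants depending on $\nu$.

Let $t_0\ge Z$. Consider the segments from $t_0$ of length $c_1/\Pi(t_0)$ whose
direction has argument in $[-\pi/4,\pi/4]$. If $c_1$ is small, \eqref{slow} and a
continuity argument show that $|\alpha-\alpha(t_0)|\le\alpha(t_0)/10$ on them. So the
solution is holomorphic on the sector they sweep out.

By \eqref{Pi}, $(1/\Pi)_z\le C$. Hence there are $c_2>0$, independent of $\nu$, and
$Z'=Z'(\nu)$ with the following property. For each $t\ge Z'$, the disc
$|z-t|\le2c_2/\Pi(t)$ lies in one of these sectors, with $\Pi(t_0)\asymp\Pi(t)$. On the
disc $|z-t|\le c_2/\Pi(t)$, Cauchy's estimate gives $\varpi_z=O(\nu\Pi(t))$. Therefore
\[
 -\frac{W_z}{W}=\frac{c_*}{\Omega_0}(\alpha+\ve_5)(2\alpha+\ve_3)(1+O(\nu))+O(\nu\Pi(t)).
\]
Each of the two factors that contain $\alpha$ is within ten percent of its positive value
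at $t_0$. Their product is comparable to $\Pi(t)$. Fixing $\nu$ small proves
\eqref{logder} and $|q|\le C|W|$ for $\Real z\ge Z'$.

For $0<\Real z\le Z'$ we use compactness in $r$ and Lemma~\ref{lem:mono}. Indeed,
$W_z<0<W$ on the real axis, also for $r=r_c$, while $-W_z/W=2/z+O(z)$ near $0$. The
assertion on $q-\frac14(d-1)(d-3)z^{-2}$ follows from the expansion at $0$ and from
$|q|\le C|W|$.

\emph{Step 3: proof of {\rm(ii)}.} Let $s=2\kappa z$, and define
\[
 j=\frac{\alpha}{\min\{\ve_3,\ve_5\}}\quad\text{if }\ell\ne d,\qquad
 j=\frac{\alpha(\alpha+\ve_3)}{\ve_5^2}\quad\text{if }\ell=d .
\]
By \eqref{kappa} and \eqref{slow}, $\alpha_s=-(\ve_3\ve_5)^{-1}g(\alpha)(1+O(\nu))$.
Using Lemma~\ref{lem:par}, we obtain in all three cases
\begin{equation}\label{jeq}
 j_s=-j(1+j)+O\big(\nu|j|(1+|j|)\big)
\end{equation}
wherever \eqref{slow} holds. On the real axis this means
$\big(\log(1+1/j)\big)_s=1+O(\nu)$. At $z=Z$ we have $s\to0$ and $j\to\infty$ as $b\to0$.
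Since $\nu$ is arbitrary, $j(s)\to1/(e^s-1)$ for each fixed $s>0$.

Fix a large $s_1$. Join $s=\pi\epsilon$ by segments to the points of the rectangle
\[
 2\pi\epsilon\le\Real s\le s_1,\qquad |\Imag s|\le2\pi .
\]
Their directions stay away from the imaginary axis, and $1/(e^s-1)$ is bounded on them.
While $j$ is bounded, $\alpha=o(1)$. So \eqref{jeq} holds with $\nu$ arbitrarily small.
By Gronwall's inequality, the solution extends holomorphically to the rectangle, and
$j\to1/(e^s-1)$ uniformly there. On the right edge $|j|\le\frac14$. By \eqref{jeq}, $|j|$
then decreases along horizontal lines. Hence the solution extends to the half-strip
$\Real s\ge2\pi\epsilon$, $|\Imag s|\le2\pi$.

For large $\Real s$, Lemma~\ref{lem:per} shows that $(a,W)$ is a holomorphic function of
$\zeta=e^{-s}$. By the identity theorem, the extension is $2\pi i$-periodic throughout the
half-strip. It therefore defines a holomorphic function on $|\zeta|\le e^{-2\pi\epsilon}$,
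and the same holds for $q$. Both $W$ and $q$ vanish at $\zeta=0$.

Finally, $W=\varpi p$. On the circle $|\zeta|=e^{-2\pi\epsilon}$,
\[
 \frac p{d-1}=\begin{cases}
 \ve_3\ve_5\,j\,(1+o(1)),&\ell<d,\\
 \ve_5^2\,j,&\ell=d,\\
 \ve_3^2\,j(1+j),&\ell>d .\end{cases}
\]
Let $w$ be $(d-1)\varpi_0$ times $\ve_3\ve_5$, $\ve_5^2$ or $\ve_3^2$, respectively. By
Lemma~\ref{lem:par}, $w\asymp b$ in each case. Since $j\to\zeta/(1-\zeta)$, we have
$W/(w\cW)\to1$ on the circle, and $|q|\le C|W|$ there by \eqref{slow}. The maximum
principle, applied first to $W/(w\cW)-1$ and then to $q/W$, extends both statements to
the disc.
\end{proof}

\section{Vortical modes}\label{app:vort}

\begin{proof}[Proof of Lemma~\ref{lem:vort}]
Regard $u$ as a one-form, and let $\mathfrak L_v$ be the Lie derivative along $v$. Since
$\nabla U$ is symmetric, the first component of $\cL(u,\eta)$ is
$(2-r)u-\mathfrak L_vu-\mathrm d(S^2\eta)$. Hence
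$\mathcal V=\{\mathrm du:(u,\eta)\in\cU\}$ is spanned by generalized eigenforms of
$2-r-\mathfrak L_v$ with $\Real\Omega>0$.

Since $v(0)=0$, the elements of $\mathcal V$ that vanish at the origin form an invariant
subspace. If it is not trivial, it contains an eigenform $\omega\ne0$. The flow
$\Xi_\tau$ of $-v$ maps $\BB$ into itself for $\tau\ge0$, and
\[
 \Xi_\tau^*\omega=e^{(\Omega+r-2)\tau}\omega .
\]
Now $v=a_0y+O(|y|^3)$, and $\omega$ is a two-form with $\omega(0)=0$. So the left side is
$O(e^{-3a_0\tau})$ at each point. But $3a_0=3\beta/d>1>2-r$ and $\Real\Omega>0$. This
forces $\omega=0$, a contradiction. Thus evaluation at the origin is injective on
$\mathcal V$, and $\dim\mathcal V\le d(d-1)/2$.

It remains to count the irrotational elements of $\cU$. The map
$(\psi,\eta)\mapsto(\nabla\psi,\eta)$ intertwines $\cL_0$ and $\cL$. Its kernel is spanned
by $(1,0)$, which is an eigenvector of $\cL_0$ with eigenvalue $2-r>0$. So the
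irrotational part of $\cU$ is the quotient of the unstable space of $\cL_0$ by this line.
The projections onto spherical harmonics commute with $\cL_0$ and preserve smoothness.
Hence the unstable space of $\cL_0$ has dimension $\sum_mh_m\cN_m$, and the lemma follows.
\end{proof}

\end{document}
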